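\documentclass[reqno,11pt]{amsart}
\usepackage{amsmath,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{ex}[theorem]{Example}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\bR}{\mathbb{R}}
\newcommand{\bC}{\mathbb{C}}
\newcommand{\bZ}{\mathbb{Z}}
\newcommand{\ve}{\varepsilon}
\newcommand{\pa}{\partial}
\newcommand{\eB}{\mathcal{B}}
\newcommand{\eT}{\mathcal{T}}
\newcommand{\eW}{\mathcal{W}}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\begin{document}

\title{Gradient Flows That Are Not Tame}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Nicolaescu proved that the gradient flow of a real analytic Morse function is tame for a dense set of analytic metrics. We show that nothing of the kind holds at degenerate critical points. We write down a polynomial on Euclidean space, with a single critical point, whose stable variety contains as an open subset a smooth hypersurface that is nowhere analytic. This stable variety therefore has no analytic stratification, even with countably many strata. We also construct a finite jet such that no function with this jet has a tame gradient flow, whatever the metric. These flows are not definable in any $o$-minimal structure with analytic cell decomposition. The same mechanism shows that no such structure is closed under parametric integration, and that the limit tangent in Thom's gradient conjecture can be a nowhere analytic function of the initial point.
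\end{abstract}

\maketitle
\tableofcontents

\section*{Introduction}

Informally, a flow is tame if all the sets that one can build from it, such as orbits, stable varieties and spaces of connecting orbits, consist of finitely many simple pieces. L.~Nicolaescu \cite{N} made this precise by asking that the graph of the flow be definable in the pfaffian closure of the subanalytic sets. He proved that a real analytic Morse function on a compact manifold has a tame gradient flow for a dense set of analytic metrics. One wants to know whether the Morse condition can be dropped.

There are good reasons to expect that it can. A bounded trajectory of an analytic gradient has finite length and converges, by the work of {\L}ojasiewicz \cite{Lo}. Its secants have a limit, as conjectured by Thom and proved by Kurdyka, Mostowski and Parusi\'nski \cite{KMP}; see \cite{DJK} for a recent account of the questions concerning a single trajectory. Nowel and Szafraniec \cite{NS} showed that the set of trajectories attracted by a critical point has the \v{C}ech cohomology of a real Milnor fiber. In the plane, Kaiser, Rolin and Speissegger \cite{KRS} proved that the transition maps at nonresonant saddles are $o$-minimal even if the saddle cannot be linearized. In the spirit of Thom's questions on analytic gradients \cite{Th}, one could hope that the stable variety of any critical point is a union of analytic strata, as it is for a nondegenerate one.

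We show that these expectations are wrong, in three ways.

First, the stable variety need not be analytically stratified. Let
\begin{equation}\label{eq: P}
P(r,X,Z,w,y)=\tfrac18X^4+\tfrac12X^2Z^2+\tfrac12rZw^2-\tfrac13Zw^3-\tfrac12r^2y^2+ryw^2,
\end{equation}
and consider the form of degree eight in $p=(\rho,a_1,b_1,\dotsc,a_4,b_4)\in\bR^9$,
\begin{equation}\label{eq: F}
F_\kappa(p)=P(\rho^2,a_1b_1,a_2b_2,a_3b_3,a_4b_4)+\kappa|p|^8 .
\end{equation}
For small $\kappa>0$ its only critical point is the origin. We prove that an open part of the set of points attracted by the origin, under the Euclidean gradient flow, is a $C^\infty$ hypersurface which is real analytic \emph{near none of its points} (Theorem \ref{th: stable}). It is classical that a center manifold can fail to be analytic at the stationary point. Here analyticity fails at ordinary points of the flow, on an open subset of a canonically defined set. For a similar polynomial with a strict minimum, the limit of the secants is a nowhere analytic function of the initial point on an open set (Theorem \ref{th: tangent}).

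Second, changing the metric does not help. There is a finite jet such that the gradient flow of \emph{any} function with this jet, with respect to \emph{any} metric, is not tame (Theorem \ref{th: jet}). Thus a single degenerate critical point can make the set of metrics in Nicolaescu's theorem empty. This follows from a universality theorem: the flow of every triangular polynomial system is a limit of rescalings of a gradient flow, and the function can be chosen independently of the metric (Theorem \ref{th: univ}).

Third, the pfaffian closure is not to blame. Our flows are not definable in any $o$-minimal structure with analytic cell decomposition. Moreover, no such structure is closed under parametric integration (Corollary \ref{cor: int}). This is in contrast with the theorem of Comte, Lion and Rolin \cite{CLR} on integrals of subanalytic functions, and it restricts the possible answers to the integration problem studied in \cite{Ka}.

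All three results have the same source. Near a degenerate critical point one coordinate can decay like $\exp(-s^\gamma)$, where $\gamma\in(0,1)$ is a constant of the motion, while another coordinate averages it against the weight $e^{-s}$. If $\gamma$ acquires an imaginary part, however small, then $s^\gamma$ spirals and the decaying coordinate eventually grows again. This prevents analytic continuation in $\gamma$.

Several ingredients have precedents. Quasianalytic, nonanalytic functions produced by several exponential scales appear in \'Ecalle's theory of cohesive functions \cite{Ec}. Lemma \ref{lemma: prop} is a classical argument of S.~Bernstein. The conservation of $a_i^2-b_i^2$, which we use to make $\gamma$ an exact first integral, is familiar from the study of linear neural networks \cite{ACH}. Theorem \ref{th: univ} is similar in spirit to Tao's universality theorem for potential wells \cite{Ta}.

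Two questions remain open after this paper. We do not decide whether analytic gradient flows are definable in \emph{some} $o$-minimal structure, necessarily without analytic cell decomposition. Nor do we decide whether stable varieties have $C^\infty$ stratifications.

The paper is organized as follows. Section \ref{s: 1} fixes the terminology and introduces the model flow behind all the examples. In Section \ref{s: 2} we prove that its stable variety is nowhere analytic. Section \ref{s: 3} contains the universality theorem and the results valid for all metrics. Sections \ref{s: 4} and \ref{s: 5} treat the stable variety and the limit tangents of explicit polynomials.

\section{Tame flows and analytic cells}\label{s: 1}

By a \emph{structure} we mean an expansion of the real field, and \emph{definable} means definable with parameters. We refer to \cite{Dr} for $o$-minimal structures.

\begin{definition}
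A function on a nonempty open subset of $\bR^n$ is \emph{nowhere analytic} if it is not real analytic on any nonempty open subset. A structure is \emph{generically analytic} if it defines no nowhere analytic function.
\end{definition}

\begin{ex}\label{ex: ga}
An $o$-minimal structure with analytic cell decomposition is generically analytic, and so are its reducts. This applies to $\bR_{an}$ and $\bR_{an,\exp}$ \cite{DM}. Lion and Speissegger \cite{LS} proved that if an $o$-minimal structure has analytic cell decomposition, then so does its pfaffian closure. The tame sets of \cite{N} are definable in the pfaffian closure of $\bR_{an}$. Hence \emph{a nowhere analytic function is never tame}.
\end{ex}

\begin{definition}
(a) Let $\xi$ be a locally Lipschitz vector field on an open set $U\subset\bR^n$, with local flow $\Phi$. We denote by $\Gamma(\xi,U)$ the set of triples $(t,p,\Phi_t(p))$ such that $t\geq0$ and the trajectory of $p$ exists and stays in $U$ during $[0,t]$. The \emph{stable variety} $W^+(q)$ of a stationary point $q$ is the set of points whose trajectories converge to $q$ as $t\to+\infty$.

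\noindent (b) A polynomial vector field $\xi=(\xi_1,\dotsc,\xi_n)$ on $\bR^n$ is \emph{triangular} if each $\xi_i$ depends only on the first $i$ coordinates.
\end{definition}

The gradient flow of a function $f$ will always be the flow of $-\nabla f$.

\begin{ex}[\emph{The model flow}]\label{ex: model}
Let $\xi_0$ be the triangular field on $\bR^5$ given by
\begin{equation}\label{eq: model}
\mu'=0,\quad x'=-\tfrac12x^3,\quad z'=-\mu x^2z,\quad w'=-zw(1-w),\quad y'=y-w^2 .
\end{equation}
Consider the trajectory which starts at $(\mu,1,z_0,w_0,y_0)$, where $0<\mu<1$, $z_0>0$ and $w_0<1$. Set
\begin{equation}\label{eq: change}
\gamma=1-\mu,\qquad \zeta=\frac{z_0}{\gamma},\qquad c=\frac{e^{\zeta}w_0}{1-w_0},
\end{equation}
and assume that $|c|<1$. Then, for $s\geq 0$,
\[
x(s)=(1+s)^{-1/2},\qquad z(s)=z_0(1+s)^{-\mu},\qquad w(s)=\frac{c}{c+e^{\zeta(1+s)^\gamma}}.
\]
The forward trajectory is bounded if and only if $y_0$ is equal to
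\begin{equation}\label{eq: Y}
Y(\mu,z_0,w_0):=\int_0^\infty e^{-s}w(s)^2\,ds=e\cdot I(\gamma,\zeta,c),
\end{equation}
where
\begin{equation}\label{eq: I}
I(\gamma,\zeta,c):=\int_1^\infty\frac{c^2e^{-s}}{\bigl(c+e^{\zeta s^\gamma}\bigr)^2}\,ds,\qquad 0<\gamma<1,\quad \zeta>0,\quad |c|<1 .
\end{equation}
The change of variables (\ref{eq: change}) is an analytic diffeomorphism from the domain of $Y$ onto the domain of $I$. The domain of $Y$ contains all the points $(\mu,z_0,0)$ with $0<\mu<1$, $z_0>0$.
\end{ex}

\section{A nowhere analytic integral}\label{s: 2}

For fixed real $\gamma$, the function $I$ is holomorphic in the other two variables. The first lemma says that in such a situation analyticity spreads along the holomorphic variables.

\begin{lemma}\label{lemma: prop}
Let $J\subset\bR$ be an open interval and $D\subset\bC^n$ a connected open set. Let $H:J\times D\to\bC$ be bounded, continuous, and holomorphic in the second variable. Suppose that the restriction of $H$ to $J\times(D\cap\bR^n)$ is real analytic near a point $(\mu_0,d_0)$. Then, for every $d_1\in D$, the germ of $H$ at $(\mu_0,d_1)$ extends holomorphically to a neighborhood of this point in $\bC\times\bC^n$.
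\end{lemma}

\begin{proof}
By the identity theorem in the second variable, the holomorphic extension of the analytic germ at $(\mu_0,d_0)$ agrees with $H$ for real $\mu$ near $\mu_0$ and all $d$ in a complex ball $D'$ centered at $d_0$. Fix a small $\delta>0$ and consider the Chebyshev coefficients
\[
h_k(d)=\frac2\pi\int_0^\pi H(\mu_0+\delta\cos\theta,d)\cos k\theta\,d\theta .
\]
They are holomorphic and uniformly bounded on $D$. After shrinking $D'$, the integrand $H(\mu_0+\delta\cos\theta,d)$ is holomorphic and bounded for $d\in D'$ and $\theta$ in a horizontal strip. Hence $|h_k|\leq Cq^k$ on $D'$, for some $q<1$.

Apply the three circles theorem along a chain of balls joining $d_0$ to $d_1$. We obtain $\vartheta>0$ such that $|h_k|\leq C'q^{\vartheta k}$ on a neighborhood $D''$ of $d_1$. The Chebyshev series of $H$ therefore converges uniformly for $d\in D''$ and $\mu$ in a complex neighborhood of $[\mu_0-\delta,\mu_0+\delta]$. Its sum is the required extension.
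\end{proof}

The function
\[
E(\gamma,\zeta):=\int_1^\infty e^{-s-\zeta s^\gamma}\,ds
\]
is holomorphic for $0<\re\gamma<1$ and $\zeta\in\bC$. It is bounded when $\gamma$ is real and $\zeta\geq0$. The next lemma shows that nothing of this bound survives for complex $\gamma$.

\begin{lemma}\label{lemma: growth}
Let $\Delta\subset\{0<\re\gamma<1\}$ be an open disk centered at a real point $\gamma_0$. There is no constant $C$ such that $|E(\gamma,\zeta)|\leq Ce^{C\zeta}$ for all $\gamma\in\Delta$ and all $\zeta\geq0$.
\end{lemma}

\begin{proof}
Suppose that $C$ exists. For real $p\geq C+1$ the Laplace transform
\[
L(\gamma)=\int_0^\infty e^{-p\zeta}E(\gamma,\zeta)\,d\zeta
\]
is holomorphic in $\Delta$, and $|L|\leq C$. For real $\gamma$, Fubini's theorem and the substitution $s=e^\sigma$ show that $L(\gamma)$ is equal to
\[
M(\gamma):=\int_0^\infty\frac{\exp(\sigma-e^\sigma)}{p+e^{\gamma\sigma}}\,d\sigma .
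\]
We continue this integral analytically along the path
\[
\frac1{\gamma_t}=\frac1{\gamma_0}-\frac{it}{\log p},\qquad 0\leq t\leq t_1:=\frac{\pi}{\gamma_0}+\pi .
\]
For large $p$ the path lies in $\Delta$, and $\gamma_0/2\leq|\gamma_t|\leq\gamma_0$. The poles of the integrand are simple. They are the points
\[
\sigma_k(t)=\frac{\log p+(2k+1)\pi i}{\gamma_t},\qquad \im\sigma_k(t)=\frac{(2k+1)\pi}{\gamma_0}-t,\qquad k\in\bZ .
\]
Since $\gamma_0<1$, the poles with $k\neq0$ stay at distance at least $\pi$ from the real axis. The pole $\sigma_0$ has real part at least $\log p$. It crosses the contour exactly once, and it ends on the line $\im\sigma=-\pi$. Deforming a compact piece of the contour in front of this pole we deduce that, at $t=t_1$,
\[
L(\gamma_{t_1})=M(\gamma_{t_1})\pm2\pi i\,\frac{\exp(\sigma_0-e^{\sigma_0})}{\gamma_{t_1}\,p}.
\]
Here $e^{\sigma_0}=-R$ with $R\geq p$, so the last fraction has modulus at least $Re^R/p\geq e^p$.

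On the other hand, at $t=t_1$ all the poles are at distance at least $\pi$ from the real axis. Hence, for real $\sigma$, the number $\gamma_{t_1}\sigma-\log p$ is at distance at least $\pi\gamma_0/2$ from the odd multiples of $\pi i$. This gives $|p+e^{\gamma_{t_1}\sigma}|\geq c_0p$, with $c_0>0$ independent of $p$, and thus $M(\gamma_{t_1})=O(1/p)$. For large $p$ we contradict the bound $|L|\leq C$.
\end{proof}

\begin{theorem}\label{th: I}
The functions $I$ and $Y$ of Example \ref{ex: model} are nowhere analytic.
\end{theorem}

\begin{proof}
It suffices to treat $I$. Suppose that it is analytic near $(\gamma_0,\zeta_0,c_0)$. Fix $c_1\in(|c_0|,1)$. For real $\gamma\in(0,1)$ the integral (\ref{eq: I}) is bounded, continuous, and holomorphic in $(\zeta,c)$ on the domain $\re\zeta>0$, $|c|<c_1$. By Lemma \ref{lemma: prop}, it extends holomorphically to a neighborhood of $(\gamma_0,\zeta_0,0)$ in $\bC^3$.

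For real values of the variables we have
\[
I(\gamma,\zeta,c)=\sum_{n\geq2}(-1)^n(n-1)E(\gamma,n\zeta)\,c^n .
\]
By the identity theorem, this is also the Taylor expansion in $c$ of the holomorphic extension. The Cauchy inequalities give a closed disk $\bar\Delta$ centered at $\gamma_0$ and constants $\delta, C>0$ such that
\[
|E(\gamma,n\zeta)|\leq C^n,\qquad \forall\gamma\in\bar\Delta,\quad \zeta\in[\zeta_0-\delta,\zeta_0+\delta],\quad n\geq2 .
\]
The intervals $[n(\zeta_0-\delta),n(\zeta_0+\delta)]$ cover a half-line, and $E$ is bounded on compact sets. Hence $E$ satisfies an estimate forbidden by Lemma \ref{lemma: growth}.
\end{proof}

We say that a structure is \emph{closed under parametric integration} if, for every definable family $g(x,\cdot)$ of integrable functions on $\bR$, the function $x\mapsto\int g(x,s)\,ds$ is definable.

\begin{corollary}\label{cor: int}
No generically analytic structure is closed under parametric integration. In particular, no $o$-minimal structure with analytic cell decomposition is.
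\end{corollary}

\begin{proof}
A structure closed under parametric integration defines $\log x=\int_1^xds/s$, hence $\exp$, hence the integrand in (\ref{eq: I}), and hence $I$.
\end{proof}

\begin{remark}\label{rem: denjoy}
The function $I$ fails to be analytic by a narrow margin. Let $(\gamma,\zeta,c)$ stay in a compact subset of its domain. The factor multiplying $e^{-s}$ in (\ref{eq: I}) is holomorphic and bounded on the polydisk of radius $\delta/\log(e+s)$ about $(\gamma,\zeta,c)$, because the argument of $\zeta s^\gamma$ remains small there. By concavity of the logarithm,
\[
\log^m(e+s)\leq \log^m(e+m)\,e^{sm/(e+m)} .
\]
The Cauchy inequalities now bound the derivatives of order $m$ of $I$ by $C^{m+1}m!\log^m(e+m)$. Thus $I$ is smooth and belongs to Denjoy's quasianalytic class. By \cite{RSW}, its restrictions to compact boxes are definable in an $o$-minimal structure. So Theorem \ref{th: I} is not an obstruction to $o$-minimality as such.
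\end{remark}

\section{Triangular flows as limits of gradient flows}\label{s: 3}

In a gradient system, if one variable acts on another, then the second acts back on the first. The back reaction is negligible when the second variable is much smaller than the first, and this is how triangular systems arise. To be independent of the metric we include among the variables a matrix which can be adjusted to it.

\begin{theorem}\label{th: univ}
Let $\xi$ be a triangular polynomial vector field on $\bR^n$ and let $N\geq n^2+n+1$. There exist a polynomial $f$ on $\bR^N$, with a critical point at $0$, and a positive integer $K$ with the following property. Let $B$ be an open ball centered at $0$, $g$ a $C^1$ Riemannian metric on $B$, and $h$ a $C^2$ function on $B$ such that
\[
|dh(p)-df(p)|=O(|p|^K)\quad\mbox{as } p\to0 .
\]
Then any structure which defines $\Gamma(-\nabla^gh,B)$ also defines $\Gamma(\xi,\bR^n)$.
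\end{theorem}

\begin{proof}
We write the points of $\bR^N$ as $p=(x,A,\eta,p')$, where $x\in\bR^n$, $A$ is an $n\times n$ matrix, $\eta\in\bR$, and $p'$ collects the remaining coordinates. Set $M=n+3$. Choose polynomials $P_i(v_1,\dotsc,v_i)$ such that $\pa P_i/\pa v_i=-\xi_i$. For $\eta\neq0$ define
\[
v_i(p)=\eta^{-M-i}(Ax)_i,\qquad f(p)=\eta^K\sum_{i=1}^n\eta^{2i}P_i\bigl(v(p)\bigr).
\]
We fix $K$ so large that $f$ is a polynomial divisible by $\eta^2$. Denote by $\Phi$ the flow of $-\nabla^gh$, by $\langle-,-\rangle_p$ the metric induced by $g$ on covectors, and by $G(p)$ the positive definite matrix $\bigl(\langle dx_i,dx_j\rangle_p\bigr)_{i,j}$.

\medskip
\noindent{\bf Step 1.} \emph{The rescaled equation.} For small $\tau>0$, the map $Q\mapsto G(0,\tau Q,\tau,0)^{-1/2}$ sends the closed unit ball of matrices centered at $G(0)^{-1/2}$ into itself. By Brouwer's theorem it has a fixed point $Q_\tau$, and $Q_\tau\to G(0)^{-1/2}$ as $\tau\to0$. Set $q_\tau=(0,\tau Q_\tau,\tau,0)$. The covectors $e_i=(Q_\tau\,dx)_i$ are orthonormal at $q_\tau$.

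Fix $R>0$ and consider the region
\[
\Omega_\tau=\bigl\{\,p;\;\;|p-q_\tau|\leq\tau^{M-1},\;\;|v(p)|\leq R\,\bigr\}.
\]
Uniformly on $\Omega_\tau$, as $\tau\to0$, we have
\[
\eta=\tau\bigl(1+O(\tau^{M-2})\bigr),\qquad A=\tau\bigl(Q_\tau+O(\tau^{M-2})\bigr),\qquad
\langle e_i,e_j\rangle_p=\delta_{ij}+O(\tau^{M-1}).
\]
Since $(Ax)_i=\eta^{M+i}v_i$, we also have $x=O(\tau^M)$. Therefore
\[
dv_i=\eta^{-M-i}(A\,dx+dA\,x)_i-(M+i)v_i\frac{d\eta}{\eta}
=\tau^{1-M-i}\bigl(e_i+O(\tau^{M-2})\bigr).
\]
The polynomial $P_i$ does not depend on $v_j$ for $j>i$, so
\[
df=\sum_{j}\eta^{K+2j}\bigl(-\xi_j(v)+O(\tau^2)\bigr)dv_j+O(\tau^{K+1})\,d\eta .
\]
Using $dh-df=O(\tau^K)$ we obtain
\[
dh=\tau^{K+1-M}\Bigl(-\sum_j\tau^j\bigl(\xi_j(v)+O(\tau)\bigr)e_j+O(\tau^{M-2})\Bigr).
\]
Set $\lambda=\tau^{2M-K-2}$ and use the time $s=t/\lambda$. Since $M-2\geq i+1$ for all $i\leq n$, the trajectories of $\Phi$ satisfy in $\Omega_\tau$
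\begin{equation}\label{eq: resc}
\frac{dv_i}{ds}=-\lambda\langle dv_i,dh\rangle_p=\xi_i(v)+O(\tau),\qquad \Bigl|\frac{dp}{ds}\Bigr|=O(\tau^M).
\end{equation}

\medskip
\noindent{\bf Step 2.} \emph{Shadowing.} Let $\beta:[0,S]\to\bR^n$ be a trajectory of $\xi$, and take $R>1+\max|\beta|$. There is a unique point $p_\tau=(x,\tau Q_\tau,\tau,0)$ with $v(p_\tau)=\beta(0)$, and $|p_\tau-q_\tau|=O(\tau^M)$. As long as $s\leq S$ and the trajectory of $p_\tau$ remains in $\Omega_\tau$, the estimates (\ref{eq: resc}) and Gronwall's inequality give
\[
|\Phi_{\lambda s}(p_\tau)-q_\tau|=O(\tau^M),\qquad |v(\Phi_{\lambda s}(p_\tau))-\beta(s)|=O(\tau).
\]
For small $\tau$ the trajectory thus cannot reach the boundary of $\Omega_\tau$, and these estimates hold for all $s\in[0,S]$.

\medskip
\noindent{\bf Step 3.} \emph{Conclusion.} We claim that, for $S\geq0$, the triple $(S,a,b)$ belongs to $\Gamma(\xi,\bR^n)$ if and only if the following holds.

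\smallskip
\emph{There exists $R$ such that for every $\delta>0$ there exist $\lambda>0$ and $p\in B$ with these properties: the trajectory of $p$ stays in $B\cap\{\eta>0\}$ during $[0,\lambda S]$, and the path $u(s)=v(\Phi_{\lambda s}(p))$ satisfies}
\[
u(0)=a,\qquad |u(S)-b|<\delta,\qquad |u|\leq R,\qquad |u'-\xi(u)|<\delta\;\mbox{ on }(0,S).
\]
The condition is necessary by Step 2. It is sufficient because, as $\delta\to0$, a subsequence of the paths $u$ converges uniformly to a trajectory of $\xi$ from $a$ to $b$. The map $v$ is semialgebraic, so the condition is a first order formula in the set $\Gamma(-\nabla^gh,B)$.
\end{proof}

\begin{theorem}\label{th: jet}
For every $N\geq31$ there exist a polynomial $f$ on $\bR^N$, with a critical point at $0$, and an integer $K$ with the following property. If $h$ is a smooth function on a ball $B$ centered at $0$ which has the same $K$-jet at $0$ as $f$, and $g$ is any $C^1$ metric on $B$, then $\Gamma(-\nabla^gh,B)$ is not definable in any generically analytic structure.
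\end{theorem}

\begin{proof}
Apply Theorem \ref{th: univ} to the field $\xi_0$ of Example \ref{ex: model}, for which $n=5$. A structure which defines $\Gamma(-\nabla^gh,B)$ defines $\Gamma(\xi_0,\bR^5)$. It then defines the set of points with bounded forward trajectory, and hence the restriction of $Y$ to any open box in its domain. By Theorem \ref{th: I} this restriction is nowhere analytic.
\end{proof}

\begin{corollary}\label{cor: nometric}
Every compact real analytic manifold $V$ of dimension at least $31$ carries a real analytic function $h$ with finitely many critical points, all but one of them nondegenerate, whose gradient flow is not tame for any $C^1$ metric on $V$.
\end{corollary}

\begin{proof}
We regard $V$ as an analytic submanifold of a Euclidean space \cite{Gra}, and we fix $p_0\in V$. An affine map $\pi$ onto $\bR^N$, $N=\dim V$, with $\pi(p_0)=0$, restricts to a chart of $V$ at $p_0$. With $f$ and $K$ as in Theorem \ref{th: jet}, set
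\[
h(p)=f(\pi(p))+|p-p_0|^{2K}\ell(p),\qquad p\in V,
\]
where $\ell$ is an affine function. At every $p\neq p_0$, the differentials of the functions $|p-p_0|^{2K}\ell$ span $T_p^*V$. By Sard's theorem we can choose $\ell$ so that $h$ is a Morse function on $V\setminus\{p_0\}$. The critical set of $h$ is a compact analytic set, so it has finitely many components. All its points other than $p_0$ are isolated in it, so it is finite.

If a gradient flow of $h$ were tame, then so would be its restriction to a small ball in the chart $\pi$. This contradicts Theorem \ref{th: jet} and Example \ref{ex: ga}.
\end{proof}

\begin{remark}
Theorem \ref{th: univ} also indicates the difficulty of proving that polynomial gradient flows are $o$-minimal in a wider sense. The equations $t'=1$, $y'=\sum_{i,j\leq m}a_{ij}t^iy^j$, $a_{ij}'=0$ form a triangular system. If its flow is $o$-minimal, then the number of isolated solutions of this Abel equation with $y(0)=y(1)$ is bounded in terms of $m$ alone. This is a statement of the same type as Hilbert's sixteenth problem, for which a uniform bound was announced only recently \cite{OAI}.
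\end{remark}

\section{The stable variety of a degenerate critical point}\label{s: 4}

In the previous section the nowhere analytic function appeared only after passing to a limit. We now find it in the phase portrait itself. All the gradients below are Euclidean.

\begin{theorem}\label{th: stable}
Let $F_\kappa$ be the polynomial (\ref{eq: F}). There is an open set $U\subset\bR^9$ such that the following hold for all sufficiently small $\kappa>0$.

\smallskip
\noindent (a) The origin is the only critical point of $F_\kappa$.

\noindent (b) The intersection of $U$ with the stable variety $W^+(0)$ of the gradient flow of $F_\kappa$ is a nonempty $C^\infty$ hypersurface which is not real analytic near any of its points.
\end{theorem}

Since $F_\kappa$ is homogeneous, $W^+(0)$ is a cone. So the same picture occurs in every neighborhood of the origin.

\begin{proof}
In Steps 1--4 we study the gradient flow $\Phi$ of $F:=F_0$.

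\medskip
\noindent{\bf Step 1.} \emph{First integrals and rescaling.} Set $r=\rho^2$ and
\[
(v_1,v_2,v_3,v_4)=(X,Z,w,y)=(a_1b_1,a_2b_2,a_3b_3,a_4b_4),\qquad \alpha_i=a_i^2-b_i^2 .
\]
These are analytic coordinates on the region $\rho>0$, $a_i>|b_i|$. The equations of the flow are $\dot a_i=-b_i\pa_{v_i}P$, $\dot b_i=-a_i\pa_{v_i}P$, $\dot\rho=-2\rho\,\pa_rP$, so that
\[
\dot\alpha_i=0,\qquad \dot v_i=-\sqrt{\alpha_i^2+4v_i^2}\;\pa_{v_i}P,\qquad \dot r=-4r\,\pa_rP .
\]
We replace the $\alpha_i$ by positive first integrals $\ve,\mu,k,l$, and we rescale $X$, $Z$ and the time:
\[
\alpha_1=\ve^{-3},\quad \alpha_2=\mu\ve^{-3},\quad \alpha_3=k\ve^{-6},\quad \alpha_4=l\ve^{-7},
\]
\[
X=\ve^{-2}x,\quad Z=\ve^{-1}z,\quad t=\ve^7s .
\]
With a prime denoting $d/ds$, the equations become
\begin{equation}\label{eq: sys}
\begin{aligned}
x'&=-m_1\bigl(\tfrac12x^3+\ve^2xz^2\bigr), & m_1&=(1+4\ve^2x^2)^{1/2},\\
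z'&=-\mu m_2\bigl(x^2z+\ve^5w^2(\tfrac12r-\tfrac13w)\bigr), & m_2&=(1+4\ve^4z^2/\mu^2)^{1/2},\\
w'&=-km_3w\bigl(z(r-w)+2\ve ry\bigr), & m_3&=(1+4\ve^{12}w^2/k^2)^{1/2},\\
y'&=lm_4r(ry-w^2), & m_4&=(1+4\ve^{14}y^2/l^2)^{1/2},\\
r'&=-\ve^6r\bigl(2zw^2+4\ve y(w^2-ry)\bigr). &&
\end{aligned}
\end{equation}
This system makes sense for small \emph{complex} $\ve$. For $\ve=0$ and $k=l=r=1$ it is the model (\ref{eq: model}). For $x>0$ we use $u=x^{-2}$ in place of $x$. It satisfies
\[
u'=m_1(1+2\ve^2z^2u).
\]

\medskip
\noindent{\bf Step 2.} \emph{A holomorphic family of convergent solutions.} We keep $\mu$ real, in the interval $J=(\frac23,\frac34)$. We collect the other parameters, and the initial values of all the unknowns except $y$, in a vector
\[
d=(\ve,k,l,u_0,z_0,w_0,r_0)\in\bC^7,\qquad\mbox{close to}\quad d^0=(0,1,1,1,1,0,1).
\]
Set $\sigma=1+s$ and
\[
\omega(s)=\exp\Bigl(-\frac12\int_0^s(1+s')^{-\mu}ds'\Bigr).
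\]
This function is decreasing, and it decays faster than any power of $s$, uniformly in $\mu\in J$. Let $\eB$ be the Banach space of bounded continuous maps $\phi:[0,\infty)\to\bC^5$. To a small $\phi\in\eB$ we associate the functions
\begin{equation}\label{eq: ansatz}
u=\sigma+\sigma^{2-2\mu}\phi_1,\quad z=\sigma^{-\mu}(1+\phi_2),\quad w=\omega\phi_3,\quad y=\omega\phi_4,\quad r=1+\phi_5 .
\end{equation}
From these we form new functions
\begin{align*}
\hat u(s)&=u_0+\int_0^sm_1(1+2\ve^2z^2u),\\
\hat z(s)&=z_0\exp\Bigl(-\mu\int_0^sm_2\Bigl(\frac1u+\frac{\ve^5w^2}{z}\bigl(\tfrac12r-\tfrac13w\bigr)\Bigr)\Bigr),\\
\hat w(s)&=w_0\exp\Bigl(-\int_0^skm_3\bigl(z(r-w)+2\ve ry\bigr)\Bigr),\\
\hat y(s)&=\int_s^\infty\exp\Bigl(-\int_s^{s'}lm_4r^2\Bigr)\,(lm_4rw^2)(s')\,ds',\\
\hat r(s)&=r_0-\ve^6\int_0^sr\bigl(2zw^2+4\ve y(w^2-ry)\bigr).
\end{align*}
These are again of the form (\ref{eq: ansatz}), for some $\hat\phi=\eT_\mu(d,\phi)\in\eB$. Indeed, if $(d,\phi)$ lies in a small fixed ball centered at $(d^0,0)$, then the following hold uniformly in $\mu\in J$.
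\begin{itemize}
\item Both $m_1-1$ and $z^2u$ are $O(\sigma^{1-2\mu})$. Hence $\hat u-\sigma=O(\sigma^{2-2\mu})$.
\item The functions $m_2/u-1/\sigma=O(\sigma^{-2\mu})$ and $w^2/z$ are integrable. Hence $\sigma^\mu\hat z$ is bounded.
\item We have $\re\bigl(km_3z(r-w)\bigr)\geq\frac12\sigma^{-\mu}$, and $y$ is integrable. Hence $\hat w=O(\omega)$.
\item We have $\re(lm_4r^2)\geq\frac34$. Hence $\hat y=O(\omega^2)$.
\item The integrand in $\hat r$ is $O(\omega)$. Hence $\hat r$ is bounded.
\end{itemize}
Thus $\eT_\mu$ is bounded on this ball, uniformly in $\mu$. It is holomorphic, because it is bounded and its value at each $s$ is holomorphic.

For $d=d^0$ we have $\hat\phi_1=\hat\phi_3=\hat\phi_5=0$. The component $\hat\phi_2$ depends only on $\phi_1$ and vanishes with it, and $\hat\phi_4=O(\|\phi_3\|^2)$. Hence $\eT_\mu(d^0,0)=0$, and the derivative $\pa_\phi\eT_\mu(d^0,0)$ has square zero. The implicit function theorem applies, with constants that are uniform in $\mu$ by the Cauchy inequalities. It gives $\delta_0>0$ and a polydisk $D$ centered at $d^0$ such that, for $(\mu,d)\in J\times D$, the map $\eT_\m u(d,-)$ has a unique fixed point of norm at most $\delta_0$. The fixed point is holomorphic in $d$, it is real for real $d$, and it yields a solution of (\ref{eq: sys}).

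This solution depends continuously on $(\mu,d)$, for the topology of locally uniform convergence in $s$. Indeed, if $(\mu_j,d_j)\to(\mu,d)$, then the corresponding solutions are locally equicontinuous. By dominated convergence, any limit of a subsequence is a fixed point of norm at most $\delta_0$, and such a fixed point is unique.

\medskip
\noindent{\bf Step 3.} \emph{The solutions sweep out a nowhere analytic hypersurface.} Let $H(\mu,d)$ be the value $y(0)$ of the solution of Step 2. The function $H$ is bounded and continuous on $J\times D$, and it is holomorphic in $d$. By (\ref{eq: Y}),
\[
H\bigl(\mu,(0,1,1,1,z_0,w_0,1)\bigr)=Y(\mu,z_0,w_0)
\]
for real $z_0,w_0$. Suppose that the restriction of $H$ to real $d$ is analytic near some point $(\mu_0,d)$. By Lemma \ref{lemma: prop}, $H$ is then analytic near $(\mu_0,d^0)$, and so $Y$ is analytic near $(\mu_0,1,0)$. This contradicts Theorem \ref{th: I}. Hence $H$ is nowhere analytic on $J\times(D\cap\bR^7)$.

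The functions $\mu,\ve,k,l,u,z,w,r,y$ are analytic coordinates on an open subset of $\bR^9$. Let $\eW\subset\bR^9$ be the graph $y=H(\mu,d)$ over the real points $(\mu,d)\in J\times D$ with $\ve>0$. It is a topological hypersurface. Suppose that it is an analytic hypersurface near one of its points. The projection which forgets $y$ maps this piece bijectively onto an open set, so it has a regular point by Sard's theorem. Near the image of that point $H$ is analytic, which is impossible. Thus $\eW$ is analytic near none of its points.

\medskip
\noindent{\bf Step 4.} \emph{The flow near $\eW$.} By (\ref{eq: ansatz}) and the equation for $r$, the trajectory of every $p\in\eW$ converges to a point $p_\infty$ at which $X=Z=w=y=0$ and $r>0$. The convergence is locally uniform on $\eW$, so $p_\infty$ depends continuously on $p$. Since $F$ decreases to $F(p_\infty)=0$, we have $F\geq0$ along these trajectories.

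Fix $p\in\eW$. All the monomials of $P$ other than $-\frac12r^2y^2$ vanish to order at least three at $p_\infty$. So the linearization of $-\nabla F$ at $p_\infty$ has one positive eigenvalue, and the other eigenvalues are zero. By the center-stable manifold theorem \cite{Va}, for every $j\geq1$ there exist a neighborhood $N_j$ of $p_\infty$ and a $C^j$ hypersurface $\eW_j$ which contains every point whose forward trajectory stays in $N_j$.

For all large $T$ there is an open neighborhood $\eW'$ of $p$ in $\eW$ such that the forward trajectories of the points of $\Phi_T(\eW')$ stay in $N_j$. Then $\Phi_T(\eW')\subset\eW_j$, and by invariance of domain $\Phi_T(\eW')$ is open in $\eW_j$. Hence $\eW$ is of class $C^j$ near $p$. As $j$ and $p$ are arbitrary, $\eW$ is of class $C^\infty$.

By the {\L}ojasiewicz inequality \cite{Lo}, there is a ball $B\subset N_1$ centered at $p_\infty$ on which $|\nabla F|\geq c|F|^\theta$, where $c>0$ and $\theta<1$. Consequently, an arc of trajectory in $B$ on which $|F|\leq\delta$ has length $O(\delta^{1-\theta})$. Fix $\delta>0$ so that this length is less than half the radius of $B$. Let $B'$ be the set of points of the concentric ball of half the radius at which $|F|<\delta$. A trajectory starting in $B'$ either stays in $B$ forever, and so starts on $\eW_1$, or it reaches the level $F=-\delta$ inside $B$.

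Take $j=1$ and $T$ so large that $\Phi_T(p)\in B'$. Since $\Phi_T(\eW')$ is open in $\eW_1$, we can choose an open neighborhood $U$ of $p$ in $\bR^9$ such that
\[
\Phi_T(U)\subset B',\qquad U\cap\Phi_T^{-1}(\eW_1)=U\cap\eW .
\]
We have proved that there is $\kappa_0>0$ such that, for every $q\in U$,
\begin{equation}\label{eq: dich}
\begin{aligned}
q\in\eW\;&\Longrightarrow\; F(\Phi_tq)\geq0\;\mbox{ for all }t\geq0,\\
q\notin\eW\;&\Longrightarrow\; F(\Phi_tq)\leq-\kappa_0|\Phi_tq|^8\;\mbox{ for some }t\geq0 .
\end{aligned}
\end{equation}

\medskip
\noindent{\bf Step 5.} \emph{Conclusion.} Use polar coordinates $p=\varrho\vartheta$, $\vartheta\in S^8$, and the time $d\tau=\varrho^6dt$. The gradient flow of $F_\kappa$ becomes
\begin{equation}\label{eq: polar}
\frac{d\vartheta}{d\tau}=-\nabla\bigl(F|_{S^8}\bigr)(\vartheta),\qquad \frac{d\log\varrho}{d\tau}=-8\bigl(F(\vartheta)+\kappa\bigr).
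\end{equation}
The first equation involves neither $\varrho$ nor $\kappa$. Let $0<\kappa<\kappa_0$ and $q\in U$.

If $q\in\eW$, then its trajectory for $\kappa=0$ converges to a nonzero point, so it covers all the times $\tau\geq0$. By (\ref{eq: dich}) we have $F(\vartheta(\tau))\geq0$ for all $\tau\geq0$. The second equation in (\ref{eq: polar}) shows that the trajectory of $q$ for $F_\kappa$ converges to the origin.

If $q\notin\eW$, then $F(\vartheta(\tau))+\kappa<0$ for some $\tau\geq0$. Thus $F_\kappa$ becomes negative along the trajectory of $q$, which therefore cannot converge to the origin. Hence $W^+(0)\cap U=\eW\cap U$, and (b) follows from Steps 3 and 4.

By (\ref{eq: polar}), $F_\kappa$ has a nonzero critical point only if $-\kappa$ is a critical value of $F|_{S^8}$. There are finitely many such values, which proves (a).
\end{proof}

\begin{corollary}
For small $\kappa>0$, the stable variety $W^+(0)$ of $F_\kappa$ is not a countable union of real analytic submanifolds of $\bR^9$. It is not definable in any generically analytic structure.
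\end{corollary}

\begin{proof}
Suppose that it is such a union. The submanifolds of dimension less than eight meet the hypersurface $W^+(0)\cap U$ in a meager subset. By Baire's theorem, one of dimension eight meets it as well. The intersection is then an analytic open piece of the hypersurface, which contradicts Theorem \ref{th: stable}. For the second assertion, note that in a small box $W^+(0)$ is the graph of a nowhere analytic function over a coordinate hyperplane.
\end{proof}

\section{Limit points and limit tangents}\label{s: 5}

By \cite{Lo} and \cite{KMP}, a bounded gradient trajectory $p(t)$ of an analytic function has a limit $p_\infty$ and, if it is not constant, a limit of secants $\lim\,(p(t)-p_\infty)/|p(t)-p_\infty|$. A variant of the previous construction shows that neither limit has to depend analytically on $p(0)$ on a dense set. We make the variable $y$ stable, and we add a variable which records the integral (\ref{eq: Y}). Let
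\[
P^+(r,X,Z,w,y,Q)=\tfrac18X^4+\tfrac12X^2Z^2+\tfrac12rZw^2-\tfrac13Zw^3+\tfrac12r^2y^2-Qyw^2,
\]
and define on $\bR^{11}$
\[
F^+_\kappa(p)=P^+(\rho^2,a_1b_1,\dotsc,a_5b_5)+\kappa|p|^8 .
\]

\begin{theorem}\label{th: tangent}
There is a nonempty open set $U\subset\bR^{11}$ with the following properties.

\smallskip
\noindent (a) Every gradient trajectory of $F_0^+$ starting in $U$ converges, and its limit is a nowhere analytic function of the initial point in $U$.

\noindent (b) If $\kappa$ is so large that $F^+_\kappa$ is positive definite, then every gradient trajectory of $F^+_\kappa$ converges to the origin, and $\lim_{t\to\infty}p(t)/|p(t)|$ is a nowhere analytic function of $p(0)\in U$.
\end{theorem}

\begin{proof}
We first take $\kappa=0$. We use the coordinates of Step 1 in the proof of Theorem \ref{th: stable}, together with
\[
\alpha_5=a_5^2-b_5^2=\nu\ve^{-6},\qquad Q=a_5b_5=\ve q .
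\]
The equations for $x$ and $z$ in (\ref{eq: sys}) do not change. With $m_5=(1+4\ve^{14}q^2/\nu^2)^{1/2}$, the others are
\begin{align*}
w'&=-km_3w\bigl(z(r-w)-2\ve^2qy\bigr), & y'&=-lm_4(r^2y-\ve qw^2),\\
r'&=-\ve^6r(2zw^2+4\ve ry^2), & q'&=\nu m_5yw^2 .
\end{align*}
We enlarge the vector $d$ by the entries $(\nu,y_0,q_0)$, close to $(1,0,0)$, and we add $q=\phi_6$ to (\ref{eq: ansatz}). We define $\hat u,\hat z,\hat w,\hat r$ as in Step 2, using the new right-hand sides, and we set
\begin{align*}
\hat y(s)&=y_0\exp\Bigl(-\int_0^slm_4r^2\Bigr)+\ve\int_0^s\exp\Bigl(-\int_{s'}^slm_4r^2\Bigr)(lm_4qw^2)(s')\,ds',\\
\hat q(s)&=q_0+\int_0^s\nu m_5yw^2 .
\end{align*}
We have $\re(lm_4r^2)\geq\frac34$, and $\omega(s')\leq e^{(s-s')/2}\omega(s)$ for $s'\leq s$. Hence $\hat y=O(\omega)$. Clearly $\hat q$ is bounded, and the other estimates are unchanged. For $d=d^0$ we have $\hat\phi_4=0$ and $\hat\phi_6=O(\|\phi\|^3)$, so the derivative $\pa_\phi\eT_\mu(d^0,0)$ still has square zero.

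The argument of Step 2 now gives a family of convergent solutions for $(\mu,d)\in J\times D$, where $D\subset\bC^{10}$ is a polydisk. The limit $q_\infty(\mu,d)=\lim_{s\to\infty}q(s)$ is attained uniformly. It is therefore bounded, continuous, and holomorphic in $d$. For $\ve=0$ and $\nu=k=l=u_0=r_0=1$ we have $y=y_0e^{-s}$, so that
\[
q_\infty=q_0+y_0\,Y(\mu,z_0,w_0).
\]
By Lemma \ref{lemma: prop} and Theorem \ref{th: I}, the restriction of $q_\infty$ to real $d$ is nowhere analytic.

The real points $(\mu,d)\in J\times D$ with $\ve>0$ parametrize an open set $U\subset\bR^{11}$. The rational function $a_5b_5/(a_1^2-b_1^2)$ is invariant under dilations, and its value at the limit point $p_\infty$ is $\ve^4q_\infty$. Hence both $p_\infty$ and $p_\infty/|p_\infty|$ are nowhere analytic functions of the initial point in $U$. This proves (a).

The equations (\ref{eq: polar}) hold for $F^+_\kappa$ as well. If this form is positive definite, they show that all the trajectories converge to the origin. The motion on the sphere does not depend on $\kappa$, so for $p(0)\in U$ the limit of $p(t)/|p(t)|$ is the point $p_\infty/|p_\infty|$ above. This proves (b).
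\end{proof}

\end{document}
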